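\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{statement}[theorem]{Statement}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\im}{\sqrt{-1}\,}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\HSC}{\operatorname{HSC}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ad}{\operatorname{ad}}
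\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\calC}{\mathcal C}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calW}{\mathcal W}
\newcommand{\calY}{\mathcal Y}

\title[Holomorphic sectional curvature on spherical manifolds]{Positive Holomorphic Sectional Curvature on Spherical Manifolds and Their Blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q15; Secondary 14M27, 53C55, 53D20}
\keywords{Positive holomorphic sectional curvature, spherical varieties, moment maps, blow-ups}

\begin{document}

\begin{abstract}
S.~Zhang proved that iterated point blow-ups of projective toric manifolds carry K\"ahler metrics with positive holomorphic sectional curvature, $\HSC>0$. We extend this theorem from toric manifolds to all projective spherical manifolds, with no restriction on the points. On a spherical manifold itself, every K\"ahler class contains such a metric. Spherical varieties are the varieties of complexity zero, and the result already fails in complexity one: for every $n\geq3$ we construct a rational projective $n$-fold with an effective action of $(\C^*)^{n-1}$ and no K\"ahler metric with $\HSC>0$.

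The existence results rest on a monotonicity formula for the curvature along the imaginary-time flow of a convex function of the moment map. The non-existence result rests on a degree inequality for foliations of codimension one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write a K\"ahler form as $\w=\im g_{j\bar k}\,dz^j\wedge d\bar z^k$. Its curvature tensor and its holomorphic sectional curvature in the direction of a nonzero $(1,0)$-vector $v$ are
\[
R_{j\bar kl\bar m}=-\partial_l\partial_{\bar m}g_{j\bar k}+g^{p\bar q}\,\partial_lg_{j\bar q}\,\partial_{\bar m}g_{p\bar k},
\qquad
\HSC(v)=\frac{R(v,\bar v,v,\bar v)}{|v|^4}.
\]
A compact K\"ahler manifold with $\HSC>0$ is projective and rationally connected. This is due to Hitchin \cite{Hit} for surfaces, and to Heier--Wong \cite{HeW} and Yang \cite{Yang} in general. Much less is known about existence. The following questions go back to Hitchin and Yau; see \cite[Problem 67]{Yau} and \cite[Section 1]{Zhang}.

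\begin{problem}\label{prob:Yau}
Is the existence of a K\"ahler metric with $\HSC>0$ preserved by blowing up? Does it characterize rational manifolds?
\end{problem}

Hitchin constructed such metrics on Hirzebruch surfaces, and Alvarez--Heier--Zheng \cite{AHZ} on projectivized vector bundles over a base with $\HSC>0$. Zhang \cite{Zhang} then treated projective toric manifolds and all their iterated point blow-ups, which answers both questions for surfaces. More recently, Li--Petersen \cite{LP} showed that every invariant K\"ahler metric on a flag manifold has $\HSC>0$; Lee \cite{Lee} gave a second proof by K\"ahler reduction.

\subsection{Main results}

Let $G$ be a connected complex reductive group, with a maximal compact subgroup $K$ and a Borel subgroup $B$. The \emph{complexity} of a $G$-variety is the codimension of a general $B$-orbit. A normal $G$-variety of complexity zero is called \emph{spherical}. Toric manifolds are the case where $G$ is a torus. Other examples are flag manifolds, horospherical manifolds, and smooth equivariant compactifications of reductive groups and symmetric spaces.

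\begin{theorem}\label{thm:main}
Every manifold obtained from a projective spherical manifold by finitely many successive blow-ups at points carries a K\"ahler metric with $\HSC>0$.
\end{theorem}

The points are arbitrary and may be infinitely near. When $G$ is a torus, this is the main theorem of \cite{Zhang}. Before any point is blown up, the K\"ahler class can also be prescribed.

\begin{theorem}\label{thm:spherical}
Every K\"ahler class on a projective spherical $G$-manifold contains a $K$-invariant K\"ahler metric with $\HSC>0$.
\end{theorem}

Blowing up a $G$-stable submanifold preserves sphericity, so centres of positive dimension are covered as well.

\begin{corollary}
Let $X$ be obtained from a projective spherical $G$-manifold by blow-ups along $G$-stable submanifolds, followed by blow-ups at arbitrary points. Then $X$ carries a K\"ahler metric with $\HSC>0$.
\end{corollary}

For instance, this applies to $\CP^3$ blown up along a conic, to $\CP^5$ blown up along the Veronese surface, to the spaces of complete quadrics, and to all point blow-ups of these manifolds and of flag manifolds.

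Our last result shows that the bound on the complexity cannot be raised.

\begin{theorem}\label{thm:counter}
For every $n\geq3$ there is a rational projective manifold of dimension $n$, with an effective action of $(\C^*)^{n-1}$, which carries no K\"ahler metric with $\HSC>0$, invariant or not.
\end{theorem}

Thus Zhang's characterization of rational surfaces fails in every higher dimension. The closest earlier result is that of Sha--Wang \cite{SW}, who constructed uniruled projective manifolds without K\"ahler metrics of positive scalar curvature, and hence without $\HSC>0$. Our obstruction is different, since our examples have K\"ahler classes of positive total scalar curvature (Remark \ref{rem:scalar}). Their tangent bundles are also uniformly RC-positive, by Qing--Sun--Zhou \cite{QSZ}.

\subsection{The strategy}

Section \ref{sec:prelim} collects the background. In Section \ref{sec:flow} we start from any invariant K\"ahler metric and deform it by the imaginary-time Hamiltonian flow of $h\circ\mu$, where $\mu$ is the moment map and $h$ is convex. Such flows are known as a source of Mabuchi geodesics \cite{MN,LW,BHKMN}, and we use them as a K\"ahler analogue of Cheeger's deformation \cite{Cheeger}. The key point is Theorem \ref{thm:monotone}: for suitable $h$, the numerator of $\HSC$ is nondecreasing along the flow. On a spherical manifold it becomes positive in finite time. The formula is related in spirit to the curvature formula for K\"ahler quotients used in \cite{Zhang}, and to the integral of squares found in \cite{LP} for flag manifolds.

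Section \ref{sec:blowup} treats blow-ups. Following \cite{Zhang}, we first degenerate the centres inside Kleiman's parameter space, so that they lie over $B$-fixed points. In the toric case the resulting blow-up is again toric. Here it need not be spherical, so a gluing construction is required. We run the flow for a long time and rescale at a $B$-fixed point. The limit is a metric on $\C^n$ into which every iterated blow-up of the origin can be inserted, keeping $\HSC>0$ and changing nothing outside a compact set.

Section \ref{sec:obstruction} is independent of the others and proves Theorem \ref{thm:counter}.

\subsection{Further discussions}

We do not settle the first question of Problem \ref{prob:Yau} for arbitrary manifolds and centres. Invariant metrics alone cannot give a positive answer. Indeed, let the circle act on the last homogeneous coordinate of $\CP^3$, and blow up a smooth cubic curve in the fixed plane. One component of the new fixed locus is an elliptic curve. It is totally geodesic for every invariant K\"ahler metric, so no such metric has $\HSC>0$. We do not know whether this threefold has a non-invariant one.

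\section{Preliminaries}\label{sec:prelim}

\subsection{Moment maps and spherical manifolds}

Let a compact connected group $K$ act on a K\"ahler manifold $(M,\w,J)$ by holomorphic isometries, with an equivariant moment map $\mu:M\to\fk^*$. We identify $\fk^*$ with $\fk$ by an invariant inner product. For $\eta\in\fk$ put $\mu^\eta=\langle\mu,\eta\rangle$, and let $\eta_M$ be the induced vector field. Our convention is $d\mu^\eta=\w(\,\cdot\,,\eta_M)$. Thus
\begin{equation}\label{eq:killing}
\eta_M^{1,0}=\im V_\eta,\qquad\text{where } V_\eta=g^{j\bar k}(\partial_{\bar k}\mu^\eta)\,\partial_j\text{ is holomorphic}.
\end{equation}
An element $\eta$ of the stabilizer algebra $\fk_x$ acts linearly on $T_xM$, and the Hessian of $\mu^\eta$ at its critical point $x$ is $(\xi,\xi')\mapsto\w(\xi,\eta\xi')$.

The \emph{symplectic slice} $N_x$ is the quotient of $\ker d\mu_x$ by the radical of $\w|_{\ker d\mu_x}$. It is a symplectic representation of $K_x$, with moment map $\mu_{N_x}^\eta(\xi)=\frac12\w(\xi,\eta\xi)$. We shall use the condition
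\begin{equation}\label{eq:slice}
\mu_{N_x}^{-1}(0)=\{0\}.
\end{equation}

A projective spherical manifold $Y$ is rational, hence simply connected, so every $K$-invariant K\"ahler form on it has a moment map.

\begin{statement}[Brion \cite{Brion}, Huckleberry--Wurzbacher \cite{HuW}]\label{st:mf}
For every $K$-invariant K\"ahler form on a projective spherical manifold, each nonempty fibre of the moment map lies in a single $K$-orbit.
\end{statement}

\begin{lemma}\label{lem:slice}
For such a form, \eqref{eq:slice} holds at every point.
\end{lemma}

\begin{proof}
Put $\lambda=\mu(x)$. The normal form of Marle and Guillemin--Sternberg \cite{Marle,GS} identifies a neighbourhood of $Kx$ with a neighbourhood of the zero section in $K\times_{K_x}((\fk_\lambda/\fk_x)^*\times N_x)$, in such a way that $\mu[k,\nu,\xi]=k\cdot(\lambda+\nu+\mu_{N_x}(\xi))$. If $\xi\neq0$ and $\mu_{N_x}(\xi)=0$, then $[1,0,s\xi]$ lies in $\mu^{-1}(\lambda)\setminus Kx$ for small $s\ne0$. This contradicts Statement \ref{st:mf}.
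\end{proof}

\subsection{Toric K\"ahler metrics}

For a smooth function $h$ on a real vector space, a complex vector $a$ and a real vector $q$, define
\begin{equation}\label{eq:Q}
Q_h(a,q)=D^4h(a,a,\bar a,\bar a)+4D^3h(a,\bar a,q)+2D^2h(q,q),
\end{equation}
where the derivatives are extended complex multilinearly. If $f$ is affine and positive, then
\begin{equation}\label{eq:flogf}
Q_{f\log f}(a,q)=\frac2f\Bigl(df(q)-\frac{|df(a)|^2}{f}\Bigr)^2\geq0.
\end{equation}

Let $\w=\ddb\varphi(s)$ be a K\"ahler form on $(\C^*)^n$, where $s_j=\log|z_j|^2$. Its moment map is $x=\nabla\varphi$. The Legendre transform $u(x)$ of $\varphi$ is its \emph{symplectic potential}. Adding a linear function to $u$ pulls $\w$ back by a diagonal matrix. We put
\[
u_0=\sum_j(x_j\log x_j-x_j),\qquad \ell=x_1+\dots+x_n,
\]
so that $u_0$ is the potential of the flat form $\w_0$.

\begin{lemma}\label{lem:toric}
Let $v$ be a $(1,0)$-vector and $a=dx(v)$. Then $|v|^2=D^2u(a,\bar a)$ and
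\[
R(v,\bar v,v,\bar v)=\min_{q\in\R^n}Q_u(a,q).
\]
The minimum is attained exactly at $q=\partial\bar\partial x(v,\bar v)$.
\end{lemma}

\begin{proof}
Use the coordinates $\log z_j$, and write $\varphi_k,u_k$ for $D^k\varphi,D^ku$ when $k\geq2$. Then $a=\varphi_2v$, $u_2=\varphi_2^{-1}$ and
\[
R(v,\bar v,v,\bar v)=-\varphi_4(v,v,\bar v,\bar v)+|\varphi_3(v,v,\cdot)|^2_{\varphi_2^{-1}}.
\]
Differentiating $\varphi_2=u_2^{-1}$ gives $\varphi_3=-u_3(\varphi_2\cdot,\varphi_2\cdot,\varphi_2\cdot)$ and
\[
\varphi_4(v,v,\bar v,\bar v)=-u_4(a,a,\bar a,\bar a)+|u_3(a,a,\cdot)|^2_{u_2^{-1}}+2|u_3(a,\bar a,\cdot)|^2_{u_2^{-1}}.
\]
Hence the curvature is $u_4(a,a,\bar a,\bar a)-2|u_3(a,\bar a,\cdot)|^2_{u_2^{-1}}$. This is the minimum of $Q_u(a,\cdot)$, attained at $q=-u_2^{-1}u_3(a,\bar a,\cdot)=\varphi_3(v,\bar v,\cdot)$.
\end{proof}

Successive blow-ups of $\C^n$ at torus-fixed points correspond to successively cutting corners off the positive orthant. Let $\Delta=\{f_1\geq0,\dots,f_d\geq0\}$ be the resulting polyhedron, where the $f_j$ are affine with primitive integral linear parts and $f_j=x_j$ for $j\le n$. Let $X_\Delta$ be the blow-up. We allow $d=n$.

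\begin{statement}[Guillemin \cite{Guillemin}, Abreu \cite{Abreu}]\label{st:abreu}
Suppose that $u-\sum f_j\log f_j$ is smooth on $\Delta$, that the restrictions of $u$ to the interiors of $\Delta$ and of its faces have positive definite Hessian, and that $u$ grows superlinearly. Then $u$ is the symplectic potential of a smooth K\"ahler form on $X_\Delta$.
\end{statement}

The cited boundary conditions are local, so they apply to unbounded $\Delta$. Superlinear growth ensures that $\nabla u$ maps onto $\R^n$.

\subsection{Ordered clusters}

An \emph{ordered cluster} of length $k$ on $Y$ is a sequence $\calC=(p_1,\dots,p_k)$ in which $p_j$ is a point of the manifold obtained by blowing up $p_1,\dots,p_{j-1}$. The final blow-up is denoted by $\Bl_\calC Y$. The images of the $p_j$ in $Y$ form the \emph{support} of $\calC$.

\begin{statement}[Kleiman \cite{Kleiman}; see {\cite[Section 4.1]{Zhang}}]\label{st:kleiman}
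The ordered clusters of length $k$ on a projective manifold $Y$ form a projective manifold $\calY_{k-1}$. There is a smooth projective morphism $\calY_k\to\calY_{k-1}$ with fibre $\Bl_\calC Y$ over $\calC$. Algebraic group actions on $Y$ lift to this family.
\end{statement}

Taking $Y=\CP^n$, we see that the clusters of length $k$ supported at $0\in\C^n$ form a projective algebraic set $\calM_k$ with an action of $\mathrm{GL}_n(\C)$.

\section{Positive holomorphic sectional curvature along moment map flows}\label{sec:flow}

\subsection{The deformation}

Let $(M,\w,J,K,\mu)$ be as in Section \ref{sec:prelim}; we do not assume that $M$ is compact. Let $h$ be a smooth invariant function near $\mu(M)$, with $D^2h\geq0$ on $\mu(M)$. Put $\zeta=dh\circ\mu:M\to\fk$, and define an endomorphism $S$ of $TM$ by
\[
S_x\xi=(d\zeta_x(\xi))_M(x).
\]
It is $K$-equivariant and independent of $J$, and it satisfies
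\begin{equation}\label{eq:S}
\w(\xi,S\xi')=D^2h(d\mu(\xi),d\mu(\xi')).
\end{equation}
For $v\in T_x^{1,0}M$ and $t\geq0$, put
\[
v_t=e^{-\im tS_x/2}\,v\in T_xM\otimes\C,\qquad a_t=d\mu(v_t).
\]

\begin{proposition}\label{prop:flow}
For each $t\geq0$, the vectors $v_t$ are the $(1,0)$-vectors of a $K$-invariant complex structure $J_t$ for which $\w$ is K\"ahler. If the action extends holomorphically to $K^\C$, then
\[
\psi_t(x)=\exp\bigl(-\im t\zeta(x)/2\bigr)\cdot x
\]
is an equivariant local diffeomorphism and $J_t=\psi_t^*J$. If moreover $M$ is compact and connected, then $\psi_t$ is a diffeomorphism isotopic to the identity.
\end{proposition}

\begin{proof}
By \eqref{eq:S}, the operator $e^{-\im tS/2}$ preserves the complexification of $\w$, and
\begin{equation}\label{eq:norm}
\frac d{dt}\bigl(-\im\w(v_t,\bar v_t)\bigr)=D^2h(a_t,\bar a_t)\geq0.
\end{equation}
So the $v_t$ form a positive Lagrangian subspace, and they define an invariant almost complex structure $J_t$ compatible with $\w$.

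Fix $x$ and put $F=h\circ\mu-\mu^{\zeta(x)}$. Since $h$ is invariant, $\zeta(y)$ fixes $\mu(y)$. Hence the Hamiltonian flow of $F$ is
\[
\Phi_s(y)=\exp(-s\zeta(x))\exp(s\zeta(y))\cdot y,\qquad s\in\R.
\]
It fixes $x$, with differential $e^{sS_x}$ there. The same formula defines $\Phi_s$ near $x$ for small complex $s$, and for all complex $s$ if $K^\C$ acts. Since it is holomorphic in $s$, analytic continuation gives
\begin{equation}\label{eq:continuation}
\pi^{1,0}\circ(d\Phi_s)_x=\pi^{1,0}\circ e^{sS_x},
\end{equation}
where $\pi^{1,0}$ is the projection defined by $J$. For $s=-\im t/2$, the kernel of the right side is the $(0,1)$-space of $J_t$, which contains no nonzero real vector. Also $\Phi_s$ is the composition of $\psi_t$ with a biholomorphism. Hence $d\psi_t$ is invertible and $\psi_t^*J=J_t$ wherever $\psi_t$ is defined. In particular, the Nijenhuis tensor of $J_t$ at $x$ vanishes for small $t$. It is real analytic in $t$, so it vanishes for all $t$. In the compact case $\psi_t$ is a covering of degree one.
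\end{proof}

We call $J_t$ the \emph{$(K,h)$-deformation of $J$ at time $t$}. Since $S$ does not depend on $J$, deforming $J_t$ for time $t'$ gives $J_{t+t'}$.

\subsection{The monotonicity formula}

\begin{theorem}\label{thm:monotone}
Let $R_t$ be the curvature tensor of $(\w,J_t)$, and let $q_t=\partial\bar\partial\mu(v_t,\bar v_t)\in\fk^*$, computed with respect to $J_t$. Then
\[
\frac d{dt}R_t(v_t,\bar v_t,v_t,\bar v_t)=Q_h(a_t,q_t),
\]
where the derivatives of $h$ are taken at $\mu(x)$.
\end{theorem}

\begin{proof}
It suffices to treat $t=0$. Keep the notation of the last proof and put $s=-\im t/2$. Near $x$, the map $\Phi_s$ identifies $(\w,J_t,v_t)$ with $(\w_t,J,v'_t)$, where
\[
\w_t=(\Phi_s)_*\w,\qquad v'_t=\pi^{1,0}e^{-\im tS_x}v
\]
by \eqref{eq:continuation}. The $t$-derivative of $\Phi_s$ at $t=0$ is the vector field $\operatorname{Re}(g^{j\bar k}F_{\bar k}\partial_j)$. Choose a basis of $\fk$, and write $\mu^b$, $V_b$ and $h_{bc}$ for the components of $\mu$, the fields in \eqref{eq:killing} and the Hessian of $h$. With $a=a_0$ and $q=q_0$, we get
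\[
\dot\w_0=-\ddb F,\qquad \dot v'_0=\sum_{b,c}h_{bc}\,a^b\,V_c(x).
\]
Take holomorphic coordinates in which the first derivatives of $g_{j\bar k}$ vanish at $x$. Subscripts $v,\bar v$ will denote derivatives along the constant coordinate fields. The derivative to be computed is then
\begin{equation}\label{eq:variation}
F_{vv\bar v\bar v}+4\operatorname{Re}R(\dot v'_0,\bar v,v,\bar v).
\end{equation}
Differentiating $\mu^c_{\bar k}=g_{j\bar k}V_c^j$, with $V_c$ holomorphic, gives at $x$
\[
\mu^c_{\bar v\bar v}=0,\qquad \mu^c_{v\bar v\bar v}=-R(V_c,\bar v,v,\bar v).
\]
Now $F$ is the composition of $\mu$ with $h-\langle\cdot,\zeta(x)\rangle$, whose differential vanishes at $\mu(x)$. The chain rule therefore yields
\begin{align*}
F_{vv\bar v\bar v}&=D^4h(a,a,\bar a,\bar a)+4D^3h(a,\bar a,q)+2D^2h(q,q)+4\operatorname{Re}D^2h(a,\mu_{v\bar v\bar v})\\
&=Q_h(a,q)-4\operatorname{Re}R(\dot v'_0,\bar v,v,\bar v).
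\end{align*}
The curvature terms cancel in \eqref{eq:variation}.
\end{proof}

For $h(\lambda)=\frac12|\lambda|^2$ we speak simply of the \emph{$K$-deformation}. In this case $Q_h=2|q|^2$.

\begin{corollary}\label{cor:preserve}
If $Q_h\geq0$ and $(\w,J)$ has $\HSC>0$ at $x$, then so does $(\w,J_t)$ for all $t\geq0$. For the $K$-deformation and $t>0$, it is enough to assume that $\HSC\geq0$ at $x$ and that $\partial\bar\partial\mu(v,\bar v)\neq0$ whenever $\HSC(v)=0$.
\end{corollary}

\subsection{Spherical manifolds}

\begin{proof}[Proof of Theorem \ref{thm:spherical}]
By averaging, choose a $K$-invariant K\"ahler form $\w$ in the given class on the spherical manifold $Y$. Take $h(\lambda)=\frac12|\lambda|^2+\e|\lambda|^4$. If $\e>0$ is small, then on the compact set $\mu(Y)$ we have
\begin{equation}\label{eq:coercive}
Q_h(a,q)\geq16\e|a|^4-96\e|\lambda|\,|a|^2|q|+2|q|^2\geq8\e|a|^4+|q|^2.
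\end{equation}
We claim that $(\w,J_t)$ has $\HSC>0$ for large $t$. The form $(\psi_t)_*\w$ then proves the theorem.

The sets of unit vectors $v\in T^{1,0}Y$ with $R_t(v_t,\bar v_t,v_t,\bar v_t)\leq0$ are compact, and they decrease with $t$ by Theorem \ref{thm:monotone}. If the claim fails, some $v\in T_x^{1,0}Y$ belongs to all of them. By \eqref{eq:coercive},
\begin{equation}\label{eq:integrable}
\int_0^\infty\bigl(|a_t|^4+|q_t|^2\bigr)\,dt<\infty.
\end{equation}
The components of $a_t$ are finite sums of polynomials times complex exponentials in $t$. So \eqref{eq:integrable} forces $a_t$ to decay exponentially. Since $|\dot v_t|\leq C|a_t|$ in a fixed norm, $v_t$ converges to some $v_\infty\in\ker d\mu_x\otimes\C$. By \eqref{eq:norm}, $\w(v_\infty,\bar v_\infty)\neq0$. Hence $\xi=v_\infty+\bar v_\infty$ defines a nonzero element of $N_x$.

Let $\eta\in\fk_x$. The $(1,0)$-space of $J_t$ is Lagrangian and $K_x$-invariant, so $\w(v_t,\eta v_t)=0$. Moreover, $\langle q_t,\eta\rangle=\w(v_t,\eta\bar v_t)$ converges, and its limit is zero by \eqref{eq:integrable}. It follows that $\w(\xi,\eta\xi)=0$ for all $\eta\in\fk_x$. This contradicts Lemma \ref{lem:slice}.
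\end{proof}

\section{Ordered cluster blow-ups}\label{sec:blowup}

In this section we prove the following statement, which does not require sphericity.

\begin{theorem}\label{thm:blowup}
Let $Y$ be a projective $G$-manifold. Let $\w$ be a $K$-invariant K\"ahler form on $Y$ with $\HSC>0$ and with moment map $\mu$. If \eqref{eq:slice} holds at every $B$-fixed point, then $\Bl_\calC Y$ carries a K\"ahler metric with $\HSC>0$ for every ordered cluster $\calC$.
\end{theorem}

We may assume that $n=\dim Y\geq2$.

\subsection{A gluing lemma}

\begin{definition}
Let $\Omega$ be a K\"ahler form on $\C^n$ with $\HSC>0$. We say that $\Omega$ \emph{accepts} $\calC\in\calM_k$ if $\Bl_\calC\C^n$ has a K\"ahler form with $\HSC>0$ which equals $\Omega$ outside a compact set.
\end{definition}

\begin{lemma}\label{lem:glue}
Suppose that $\Omega$ accepts $\calC$, and let $\BB$ be a sufficiently large ball centred at $0$. Let $\calC_j\to\calC$ in $\calM_k$, and let $\Omega_j$ be K\"ahler forms converging smoothly to $\Omega$ on $\overline\BB$. Then, for large $j$, $\Bl_{\calC_j}\BB$ has a K\"ahler form with $\HSC>0$ which equals $\Omega_j$ near $\partial\BB$.
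\end{lemma}

\begin{proof}
Let $\sigma:\Bl_\calC\C^n\to\C^n$ be the projection. Let $\widetilde\Omega$ be a form as in the definition, equal to $\Omega$ outside a ball $\BB'\Subset\BB$. Extend $\widetilde\Omega-\sigma^*\Omega$ by zero to $\Bl_\calC\CP^n$. Its class vanishes on a line at infinity, so it is a real combination of the total transforms $E_i$ of the exceptional divisors. By the $\partial\bar\partial$-lemma,
\[
\widetilde\Omega=\sigma^*\Omega+\sum_ic_i\theta_i+\ddb\phi.
\]
Here $\theta_i$ is the curvature of a metric on $\mathcal O(E_i)$ for which the canonical section has norm one outside $\BB'$. The function $\phi$ is pluriharmonic on $\CP^n\setminus\overline{\BB'}$, which is a union of pairwise intersecting hyperplanes. So $\phi$ is constant there, and we take the constant to be zero.

The divisors $E_i$ extend to the family of Statement \ref{st:kleiman}. After enlarging $\BB'$ slightly, extend their metrics and $\phi$ smoothly, keeping the same normalization outside $\BB'$. Positivity of a form and of its $\HSC$ are open conditions on compact sets. Thus $\Omega$ accepts $\calC_j$ for large $j$, with a form equal to $\Omega$ outside $\BB'$.

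Finally, write $\Omega_j-\Omega=\ddb\phi_j$ on $\BB$ with $\phi_j\to0$ in $C^\infty_{\mathrm{loc}}$. Let $\chi\in C_c^\infty(\BB)$ equal $1$ near $\overline{\BB'}$. For large $j$, the form $\Omega_j-\ddb(\chi\phi_j)$ is K\"ahler with $\HSC>0$. It equals $\Omega$ near $\overline{\BB'}$, so the two constructions fit together.
\end{proof}

\subsection{Toric models}

Let $\calW$ be the set of functions
\[
w(\ell)=\sum_iC_i(\ell+e_i)\log(\ell+e_i)+(\text{an affine function of }\ell),
\]
where the sum is finite, $C_i,e_i>0$, and at least two of the $e_i$ are distinct. Let $\Omega_w$ be the $U(n)$-invariant form on $\C^n$ with symplectic potential $u_0+w(\ell)$. It is the push-forward of $\w_0$ by $y\mapsto e^{w'(|y|^2)/2}y$. Put
\[
w_*=(\ell+1)\log(\ell+1)+(\ell+2)\log(\ell+2).
\]

\begin{lemma}\label{lem:cutoff}
Each $\Omega_w$ with $w\in\calW$ has $\HSC>0$. Moreover, let $\Delta$ be as in Statement \ref{st:abreu}, with cuts so small that $f_j>0$ on $\Delta\cap\{\ell\geq1\}$ for $j>n$. Let $b\in\R^n$, and put
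\[
\rho=\sum_{j>n}f_j\log f_j+\langle b,x\rangle.
\]
Let $0\le\chi\le1$ be a smooth function of $\ell$, equal to $1$ for $\ell\leq2$ and to $0$ for $\ell\geq3$. For large $t$, the function $u=u_0+\chi\rho+tw_*$ is the symplectic potential of a K\"ahler form on $X_\Delta$ with $\HSC>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:toric} and continuity, the curvature assertions follow from an estimate
\begin{equation}\label{eq:goal}
D^2u(a,\bar a)^2\leq C\,Q_u(a,q)
\end{equation}
in the interior of $\Delta$, with $C$ uniform on bounded sets. Put $\alpha_j=df_j(a)/\sqrt{f_j}$.

First work outside the shell $2\leq\ell\leq3$. There $u$ is, up to a linear function, the sum of $tw_*$ and of the terms $f_j\log f_j$ with $j\leq d$ or with $j\leq n$. By \eqref{eq:flogf}, $Q=Q_u(a,q)$ is a sum of squares whose coefficients are bounded below on bounded sets. The two squares coming from $w_*$ show that $|\ell(a)|^2$ and $\ell(q)$ are $O(\sqrt Q)$. The others show that
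\[
df_j(q)-|\alpha_j|^2=O(\sqrt Q).
\]
Summing over $j\leq n$ gives $\sum_{j\leq n}|\alpha_j|^2=O(\sqrt Q)$. Hence $q=O(\sqrt Q)$, and then every $|\alpha_j|^2$ that occurs is $O(\sqrt Q)$. Since $D^2u(a,\bar a)=\sum|\alpha_j|^2+tw_*''|\ell(a)|^2$, this proves \eqref{eq:goal}. The same argument applies to $u_0+w$ for every $w\in\calW$.

On the closed shell, $\chi\rho$ is smooth. For $\alpha\in\C^n$ and $q\in\R^n$, put $a_j=\sqrt{x_j}\,\alpha_j$ and
\[
P_t(x,\alpha,q)=\frac23\sum_{j\leq n}(q_j-|\alpha_j|^2)^2+Q_{\chi\rho}(a,q)+tQ_{w_*}(a,q).
\]
Since $x_j\leq3$, we have $Q_u\geq P_t$. Consider the compact set where $x$ lies in the closed shell and $|\alpha|^4+|q|^2=1$. On it $Q_{w_*}\geq0$. At a zero of $Q_{w_*}$ we have $\ell(a)=\ell(q)=0$, so $Q_{\chi\rho}=\chi Q_\rho\geq0$. The first sum is positive at such a point, because $q_j=|\alpha_j|^2$ and $\ell(q)=0$ would force $\alpha=q=0$. By compactness and homogeneity, for large $t$ there is $c>0$ with
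\[
P_t\geq c\,(|\alpha|^4+|q|^2).
\]
This gives \eqref{eq:goal} on the shell. Taking $\alpha=0$ gives the convexity required by Statement \ref{st:abreu} on the shell, faces included. Elsewhere the convexity is clear.
\end{proof}

\begin{proposition}\label{prop:radial}
If $\calC\in\calM_k$ is fixed by the scalar matrices, then $\Omega_w$ accepts $\calC$ for some $w\in\calW$.
\end{proposition}

\begin{proof}
By Borel's fixed point theorem, the closure of the orbit of $\calC$ under the diagonal torus contains a fixed cluster $\calC_0$. Then $\Bl_{\calC_0}\C^n=X_\Delta$ for some $\Delta$ as in Lemma \ref{lem:cutoff}. That lemma, with $b=0$, shows that $\Omega_{w_1}$ accepts $\calC_0$ for some $w_1\in\calW$. By Lemma \ref{lem:glue}, it accepts $g\calC$ for some diagonal matrix $g$. Thus $g^*\Omega_{w_1}$ accepts $\calC$. This form has symplectic potential $u_0+w_1+\langle b,x\rangle$ for some $b$.

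To remove the linear term, apply Lemma \ref{lem:cutoff} to the orthant and this $b$, and fix a large $t$. Put
\[
u_\e=u_0+\chi\langle b,x\rangle+tw_*(\ell)+\e w_1(\ell/\e).
\]
The corresponding form $\Omega_\e$ on $\C^n$ has $\HSC>0$, by Lemma \ref{lem:toric} and \eqref{eq:flogf}. As $\e\to0$, the function $\e^{-1}u_\e(\e x)-u_0(x)$ converges smoothly on compact sets to $w_1+\langle b,x\rangle$, modulo affine functions of $\ell$. So $\e^{-1}\Omega_\e$ converges to $g^*\Omega_{w_1}$ after pulling back by suitable scalars. Scalars fix $\calC$, and Lemma \ref{lem:glue} shows that $\Omega_\e$ accepts $\calC$ for small $\e$. Outside a compact set, $\Omega_\e=\Omega_w$ with $w=tw_*+\e w_1(\cdot/\e)\in\calW$.
\end{proof}

\subsection{The rescaling limit at a Borel-fixed point}

Let $(Y,\w,J)$ be as in Theorem \ref{thm:blowup}, and let $T=K\cap B$, a maximal torus of $K$. Let $J^{(t)}$ be obtained from $J$ by the $K$-deformation at time $t$, followed by the $T$-deformation at time $t$. By Corollary \ref{cor:preserve}, $(\w,J^{(t)})$ has $\HSC>0$.

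Fix a $B$-fixed point $p$, and put $\lambda=\mu(p)$ and $L=K_p\supset T$. The orbit $Kp=Gp$ is a complex submanifold. Hence there is an orthogonal splitting
\[
V:=T_pY=U\oplus N,\qquad U=T_p(Kp),\quad N=\ker d\mu_p=N_p.
\]
As $d\mu_p$ is injective on $U$, the group $L$ is the connected group $K_\lambda$, and $\lambda$ lies in the centre of its Lie algebra $\fl$. In particular, Proposition \ref{prop:flow} gives a biholomorphism $(Y,J^{(t)})\to(Y,J)$ which fixes every $B$-fixed point.

Let $S^K$ be the operator $S$ of the $K$-deformation. At $p$ it vanishes on $N$. It sends $\eta_Y(p)$ to $[\eta,\lambda]_Y(p)$, so on $U$ it is the isotropy action of $-\lambda$, which is complex linear. By \eqref{eq:S},
\begin{equation}\label{eq:definite}
\w(\xi,\lambda\xi)=-|d\mu_p(\xi)|^2<0\qquad(0\neq\xi\in U).
\end{equation}
Thus $-\im S_p^K$ has positive eigenvalues on $U^{1,0}$ and negative eigenvalues on $U^{0,1}$.

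Identify $V$ with the flat space $(\C^n,\w_0,J_0)$, and put $\ell(y)=|y|^2$. Let $L_N$ denote the group $L$ acting by isotropy on $N$ and \emph{trivially} on $U$. The torus $T$ acts by isotropy on all of $V$. Moment maps on $V$ are normalized to vanish at $0$. For a $U(n)$-invariant complex structure $I$ compatible with $\w_0$, let $\Psi(I)$ be the result of the $L_N$-deformation followed by the $T$-deformation, both at time $1$.

\begin{lemma}\label{lem:limit}
Choose an $L$-equivariant Darboux chart at $p$, modelled on $V$, whose differential at $p$ is the identity. In the coordinate $y=\sqrt t\,x$, the structures $(t\w,J^{(t)})$ converge to $(\w_0,\Psi(J_0))$ as $t\to\infty$, smoothly on compact subsets of $V$.
\end{lemma}

\begin{proof}
The torus $T$ acts linearly in the chart, so $tS^T_x=S^T_y$. It remains to treat the $K$-deformation.

Let $\alpha_x(\eta)=\eta_Y(x)$. Then $S^K_x=\alpha_x\circ d\mu_x$ and $d\mu_x\circ\alpha_x=-\ad\mu(x)$. For $x$ near $p$, let $\fk=\fl_x\oplus\fm_x$ be the orthogonal splitting given by the eigenvalues of $\ad\mu(x)$ near $0$ and by the remaining eigenvalues. It is smooth in $x$. We have $S^K=S'+S''$, where
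\[
S'_x=\alpha_x\circ\pr_{\fm_x}\circ\, d\mu_x,\qquad S''_x=\alpha_x\circ\pr_{\fl_x}\circ\, d\mu_x,\qquad S'S''=S''S'=0.
\]

Put $\beta_x=\alpha_x\circ\pr_{\fl_x}$. For an orthonormal basis $(\eta_c)$ of $\fk$,
\[
S''_x\xi=\sum_c\w(\xi,\beta_x\eta_c)\,\beta_x\eta_c.
\]
The map $\beta$ vanishes along $Kp$. Since $d\mu_p$ vanishes on $N$, the derivative of $\beta\eta$ at $p$ in a direction $\nu\in N$ is $(\pr_\fl\eta)\nu$. By Taylor's formula, $tS''_x$ converges smoothly to $S_y^{L_N}$.

The rank of $S'_x$ is at most $\dim\fm_x=\dim_\R U$. Hence there is a smooth splitting
\[
V\otimes\C=U_x^+\oplus U_x^-\oplus\ker S'_x,
\]
in which the eigenvalues of $\mp\im S'_x$ on $U^\pm_x$ have real parts at least some $c>0$. Split $\ker S'_x=N_x^+\oplus N_x^-$ smoothly, extending $N^{1,0}\oplus N^{0,1}$. The space $T_x^{1,0}Y$ is the graph of a linear map
\[
A_x:U_x^+\oplus N_x^+\longrightarrow U_x^-\oplus N_x^-,\qquad A_p=0.
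\]
Its image under $e^{-\im tS'_x/2}$ is the graph of $e^{-\im tS'_x/2}A_xe^{\im tS'_x/2}$. On each summand involved, the exponential factors are either the identity or exponentially small in $t$, together with all their $y$-derivatives. So these graphs converge smoothly to $V^{1,0}$. Applying $e^{-\im tS''_x/2}$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:Cn}
There is a biholomorphism $\Xi:(V,\Psi(J_0))\to\C^n$ which commutes with the scalar circle $S^1$ and satisfies $\Xi(0)=0$ and $d\Xi_0=\mathrm{id}$.
\end{lemma}

\begin{proof}
For $\Gamma=L_N$ or $T$, the $\Gamma$-deformation equals the deformation for the group $\Gamma\times S^1$, with moment map $\mu=(\mu_\Gamma,\ell)$ and $h=\frac12|\mu_\Gamma|^2+\ell$. Suppose that this action complexifies. The point $\psi_1(y)$ is reached from $y$ by the upward gradient flow of $\mu^\zeta$, where $\zeta=(\mu_\Gamma(y),1)$. Therefore
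\[
|\zeta|\,|\mu(\psi_1(y))|\geq\mu^\zeta(y)=|\mu_\Gamma(y)|^2+\ell(y).
\]
For $\ell(y)\geq1$ this gives $|\mu(\psi_1(y))|^2\geq\ell(y)$. So $\psi_1$ is a proper local diffeomorphism of $V$, hence a diffeomorphism.

This applies first to $\Gamma=L_N$ and $J_0$. The resulting map is $T\times S^1$-equivariant, so the action of $T\times S^1$ complexifies for the deformed structure, and the argument applies to $\Gamma=T$. Compose the two maps, and normalize the differential at $0$ by a linear map.
\end{proof}

\subsection{Inserting a cluster into the limit}

For a smooth function $c(\ell)\geq0$, let $J[c]$ be the $(S^1,w)$-deformation of $J_0$ at time $1$ on $V\setminus\{0\}$, where $w''=c/\ell$. It is the pull-back of $J_0$ by $y\mapsto e^{w'(\ell)/2}y$, and its symplectic potential is $u_0+w$. Constant functions $c$ give cone metrics. The next lemma allows the cone angle to vary slowly once $\Psi$ is applied.

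\begin{lemma}\label{lem:slow}
The structure $(\w_0,\Psi(J_0))$ has $\HSC>0$ on $V$. For every $C>0$ there is $\delta>0$ such that $(\w_0,\Psi(J[c]))$ has $\HSC>0$ on $\{\ell\geq1\}$ whenever
\[
0\leq c\leq C,\qquad |\ell c'|+|\ell^2c''|\leq\delta\qquad\text{for }\ell\geq1.
\]
\end{lemma}

\begin{proof}
Let $Z\subset T$ be the identity component of the centre of $L$, and let $T'\subset T$ be the maximal torus of the derived group of $L$. Put $H=L_N\times Z$. For commuting actions on $V$, the product of the two operators $S$ vanishes in either order. Hence $\Psi$ is the $H$-deformation followed by the $T'$-deformation. By Corollary \ref{cor:preserve}, it suffices to consider the $H$-deformation. Conditions \eqref{eq:slice} and \eqref{eq:definite} give
\begin{equation}\label{eq:H}
\mu_H(y)\neq0\qquad(y\neq0).
\end{equation}

Suppose first that $c$ is constant. We check the second criterion of Corollary \ref{cor:preserve}. If $c=0$, the metric is flat, and $\partial\bar\partial\mu_H(v,\bar v)=\mu_H(v+\bar v)\neq0$. This holds at the origin too, and proves the first assertion.

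If $c>0$, take $w=c\,\ell\log\ell$. Given $y\ne0$, choose unitary coordinates in which no coordinate of $y$ vanishes. Lemma \ref{lem:toric} and \eqref{eq:flogf} show that $\HSC(v)\geq0$, and that equality forces
\[
\partial\bar\partial\ell(v,\bar v)=\sum_j\frac{|a_j|^2}{x_j}=\frac{|\ell(a)|^2}{\ell}.
\]
By the Cauchy--Schwarz inequality, $a$ is then proportional to $x$. So $v$ is tangent to the holomorphic curve $\C^*y$. On this curve $\mu_H$ is $\ell$ times a constant vector, which is nonzero by \eqref{eq:H}. Hence $\partial\bar\partial\mu_H(v,\bar v)\neq0$.

The curvature of the time $1$ deformation of $J[c]$ along the sphere $\{\ell=1\}$ depends continuously on $(c(1),c'(1),c''(1))$. We have just shown that $\HSC>0$ for the triples in $[0,C]\times\{0\}\times\{0\}$. By compactness, the same holds if $0\le c(1)\le C$ and $|c'(1)|+|c''(1)|\leq\delta$, for some $\delta>0$. By Corollary \ref{cor:preserve}, it then holds at all times $r\geq1$. Finally, $S^H$ is homogeneous of degree two. So the time $1$ deformation of $J[c]$ near $\{\ell=r\}$ is homothetic to the time $r$ deformation of $J[c(r\,\cdot)]$ near $\{\ell=1\}$.
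\end{proof}

\begin{proposition}\label{prop:accept}
The form $\Omega=\Xi_*\w_0$ accepts every cluster $\calC\in\calM_k$.
\end{proposition}

\begin{proof}
Since $\calM_k$ is projective, the dilates $r\calC$ converge as $r\to\infty$ to a cluster $\calC'$ fixed by the scalars. By Proposition \ref{prop:radial}, some $\Omega_w$ with $w\in\calW$ accepts $\calC'$. Put
\[
c_*(\ell)=\ell w''(\ell)=\sum_i\frac{C_i\,\ell}{\ell+e_i},\qquad C=\sum_iC_i,
\]
and let $\delta$ be given by Lemma \ref{lem:slow}. Choose $\chi:[0,\infty)\to[0,1]$ with compact support, equal to $1$ on $[0,2]$, and varying so slowly in $\log\ell$ that $C(|\ell\chi'|+|\ell^2\chi''|)\leq\delta/2$. Set
\[
c_\e(\ell)=\chi(\ell)\,c_*(\ell/\e).
\]
Let $w_\e''=c_\e/\ell$, with $w_\e'=0$ near infinity. The function $w_\e$ is smooth at $0$, so $J[c_\e]$ is defined on all of $V$.

For small $\e$, the structure $(\w_0,\Psi(J[c_\e]))$ has $\HSC>0$ everywhere. On $\{\ell\geq1\}$ this follows from Lemma \ref{lem:slow}. On $\{\ell<2\}$ it follows from Corollary \ref{cor:preserve}, because there $(\w_0,J[c_\e])$ is homothetic to a piece of $\Omega_w$.

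The $S^1$-deformation commutes with $\Psi$. By Proposition \ref{prop:flow}, the map
\[
\Xi_\e=e^{w_\e'(\ell)/2}\,\Xi:(V,\Psi(J[c_\e]))\longrightarrow\C^n
\]
is therefore a local biholomorphism. It equals $\Xi$ outside a compact set, so it is a biholomorphism. Thus $\Omega_\e=(\Xi_\e)_*\w_0$ has $\HSC>0$ and equals $\Omega$ outside a compact set.

For $\e\ell\leq2$ we have $w_\e'(\e\ell)=w'(\ell)+b_\e$ with $b_\e$ constant. Since $w_\e'(0)\leq0$, the numbers $b_\e$ are bounded above, and $r_\e=\sqrt\e\,e^{b_\e/2}$ tends to $0$. Moreover,
\[
r_\e^{-1}\,\Xi_\e(\sqrt\e\,y)\longrightarrow e^{w'(|y|^2)/2}y
\]
smoothly on compact sets. In the coordinate $z/r_\e$, the form $\e^{-1}\Omega_\e$ thus converges to $\Omega_w$, while $\calC$ becomes $r_\e^{-1}\calC$, which converges to $\calC'$. By Lemma \ref{lem:glue}, $\Omega_\e$ accepts $\calC$ for small $\e$. Hence so does $\Omega$.
\end{proof}

\subsection{Proof of the main theorem}

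\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Suppose first that the support of $\calC$ consists of $B$-fixed points. Pull $\calC$ back to a cluster $\calC^{(t)}$ on $(Y,J^{(t)})\simeq(Y,J)$. Its support is unchanged.

Let $p$ be a point of the support. By Lemmas \ref{lem:limit} and \ref{lem:Cn}, there are smooth charts centred at $p$ in which $(t\w,J^{(t)})$ converges on compact sets to $\Omega$ and the standard complex structure of $\C^n$. These charts can be made holomorphic. Indeed, on a fixed ball $|z|^2$ is uniformly strictly plurisubharmonic for $J^{(t)}$ when $t$ is large, and $\bar\partial_{J^{(t)}}z_j\to0$. H\"ormander's estimate \cite{Hormander} and interior elliptic estimates give $J^{(t)}$-holomorphic functions that converge to the $z_j$ smoothly on compact subsets. We normalize them to vanish at $p$, and let the radius tend to infinity along a diagonal sequence.

In these holomorphic charts, the part of $\calC^{(t)}$ over $p$ is a point of a fixed compact space $\calM_k$. Pass to a sequence $t\to\infty$ along which it converges, for every $p$ in the support. By Proposition \ref{prop:accept} and Lemma \ref{lem:glue}, for large $t$ we can blow up this part, keeping $\HSC>0$ and changing $t\w$ only in a fixed ball of the chart. These balls shrink to distinct points of $Y$, so they are eventually disjoint. This gives the required metric on $\Bl_\calC Y$.

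Now let $\calC\in\calY_{k-1}$ be arbitrary. By Borel's fixed point theorem, the closure of $G\cdot\calC$ contains a $B$-fixed cluster $\calC_0$. Its support consists of $B$-fixed points, so $\Bl_{\calC_0}Y$ has a K\"ahler metric with $\HSC>0$. By Kodaira--Spencer \cite[Theorem 15]{KS}, this metric extends to a smooth family of K\"ahler metrics on the nearby fibres of $\calY_k\to\calY_{k-1}$. Those sufficiently close still have $\HSC>0$. One of these fibres is $\Bl_{g\calC}Y\simeq\Bl_\calC Y$ for some $g\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:spherical} provides a $K$-invariant metric with $\HSC>0$. By Lemma \ref{lem:slice}, Theorem \ref{thm:blowup} applies to it.
\end{proof}

\section{Rational manifolds without positive holomorphic sectional curvature}\label{sec:obstruction}

\subsection{A degree inequality}

The following argument integrates a Bochner formula along level sets, an idea used by Stern \cite{Stern} for the scalar curvature of three-manifolds.

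\begin{proposition}\label{prop:foliation}
Let $(X,\w)$ be a compact connected K\"ahler manifold of dimension $n\geq2$ with $\HSC>0$. Let $\calN$ be a line bundle, and let $0\neq\alpha\in H^0(X,T^*X\otimes\calN)$ satisfy $\alpha\wedge d\alpha=0$. Then
\[
c_1(\calN)\cdot[\w]^{n-1}>0.
\]
\end{proposition}

\begin{proof}
Where $\alpha\neq0$, it is locally a multiple of $df$ for a holomorphic submersion $f$. Put
\[
\phi=\log|df|^2,\qquad\Theta=\ddb\phi,\qquad\gamma=e^{-\phi}\im df\wedge d\bar f.
\]
The forms $\Theta$ and $\gamma$ do not depend on $f$, and $\Theta$ is the curvature of $\calN$ as a quotient of $TX$. Let $v$ be a unit normal to $\ker\alpha$. Since curvature increases in quotients, $\Theta_{v\bar v}\geq\HSC(v)$. A computation in a unitary frame containing $v$ gives
\[
\Theta\wedge\w^{n-1}=\tfrac1n\Theta_{v\bar v}\,\w^n+(n-1)\,\Theta\wedge\gamma\wedge\w^{n-2}.
\]
Moreover,
\[
\Theta\wedge\gamma+\ddb\gamma=\im\partial\phi\wedge\bar\partial\phi\wedge\gamma\geq0.
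\]
Combining these facts, we obtain
\begin{equation}\label{eq:pointwise}
\Theta\wedge\w^{n-1}+(n-1)\ddb\gamma\wedge\w^{n-2}\geq\tfrac1n\HSC(v)\,\w^n>0.
\end{equation}

Choose a modification $\sigma:\widetilde X\to X$, with $\widetilde X$ smooth, on which the zero ideal of $\alpha$ becomes the ideal of an effective divisor $D$. Then $(\sigma^*\calN)(-D)$ is a quotient line bundle of $\sigma^*TX$. Hence $\sigma^*\Theta$ and $\sigma^*\gamma$ extend smoothly to $\widetilde X$, and the former represents $2\pi(\sigma^*c_1(\calN)-[D])$. Integrating \eqref{eq:pointwise} over $\widetilde X$ and using Stokes' theorem gives
\[
c_1(\calN)\cdot[\w]^{n-1}>[D]\cdot\sigma^*[\w]^{n-1}\geq0.\qedhere
\]
\end{proof}

Let $\pi:X\to\CP^1$ be a surjective holomorphic map with fibre class $F$. Put $D_\pi=\sum(m_E-1)E$, where $E$ runs over the components of the fibres and $m_E$ is the multiplicity of $E$. The differential $d\pi$ is a section of $T^*X\otimes\mathcal O(2F-D_\pi)$. Thus $\HSC>0$ implies
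\begin{equation}\label{eq:pencil}
D_\pi\cdot[\w]^{n-1}<2F\cdot[\w]^{n-1}.
\end{equation}

\subsection{The example}

Let $C$ be the smooth projective model of the curve $y^3=s^{12}-1$. The triple cover $s:C\to\CP^1$ has exactly twelve branch points, and $y$ is a local coordinate above each of them. Let $\tau$ be a primitive cube root of unity, and let $\mathbb Z/3$ act on $\CP^2\times C$ by
\[
([1:z_1:z_2],(s,y))\longmapsto([1:\tau^2z_1:\tau z_2],(s,\tau y)).
\]
The quotient $X'$ is projective and carries an effective action of $(\C^*)^2$. It is rational, since its function field is $\C(s,z_1y,z_2y^2)$.

Near the fibre over a branch point, $X'$ is isomorphic to a neighbourhood of the central fibre of the toric variety $(\CP^2\times\C)/(\mathbb Z/3)$. Let $e_1,e_2,e_3$ be the ray generators for $\CP^2$, so that $e_1+e_2+e_3=0$, and let $o$ be the ray generator for $\C$. With indices modulo $3$, put
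\[
a_i=\tfrac13(o+2e_i+e_{i+1}),\qquad m_i=\tfrac12(o+a_i+e_{i+1}).
\]
We have $a_{i+1}=a_i-e_i$. So, for each $i$, the vectors $e_i,e_{i+1},a_i$ form a basis of the lattice of the quotient. In this basis
\[
o=(-2,-1,3),\qquad m_i=(-1,0,2).
\]
Star subdivision at $a_i$ and then at $m_i$ replaces the cone $\langle e_i,e_{i+1},o\rangle$ by the five unimodular cones
\[
\langle e_i,e_{i+1},a_i\rangle,\quad\langle e_i,a_i,o\rangle,\quad\langle e_{i+1},a_i,m_i\rangle,\quad\langle o,a_i,m_i\rangle,\quad\langle e_{i+1},o,m_i\rangle.
\]
These subdivisions are weighted blow-ups of isolated points. Performing them over all twelve branch points gives a rational projective threefold $X$, smooth and with an effective $(\C^*)^2$-action, and a map $\pi:X\to\CP^1$.

Let $D_i,A_i,M_i,O$ be the divisors corresponding to $e_i,a_i,m_i,o$. Each of the twelve singular fibres has the form
\[
F=\sum_iA_i+2\sum_iM_i+3O.
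\]

\begin{lemma}\label{lem:volume}
For every K\"ahler class $\kappa$ on $X$ and each singular fibre,
\[
\sum_iA_i\cdot\kappa^2\leq\tfrac23\,F\cdot\kappa^2.
\]
\end{lemma}

\begin{proof}
Let $d$ be the $\kappa$-degree of a line in a general fibre $\CP^2$. Then $F\cdot\kappa^2=d^2$ and $F\cdot D_i\cdot\kappa=d$.

The fan of $A_i$ has rays $(1,0),(0,1),(-1,0),(-2,-1)$, coming from $e_i,e_{i+1},m_i,o$. So $A_i$ is the Hirzebruch surface $\mathbb F_2$. The curve $A_i\cap D_i$ is a section of square $2$; call its degree $p_i$. The curve $A_i\cap D_{i+1}$ is a fibre of the ruling; call its degree $r_i$. The negative section $A_i\cap M_i$ then has degree $p_i-2r_i>0$, and
\[
A_i\cdot\kappa^2=2r_i(p_i-r_i)\leq\tfrac12p_i^2.
\]
The surface $M_i$ is $\CP^2$, and both $M_i\cap A_i$ and $M_i\cap D_{i+1}$ are lines in it. Intersect the singular fibre with $D_{i+1}$, and keep only the contributions of $A_i$, $M_i$ and $A_{i+1}$. This gives
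\[
d\geq r_i+2(p_i-2r_i)+p_{i+1}\geq\tfrac12p_i+p_{i+1}.
\]
Multiply by $p_{i+1}$ and sum over $i$. With $P=\sum p_i$, the result is $dP\geq\frac34\sum p_i^2+\frac14P^2$. Hence
\[
\tfrac34\sum_ip_i^2\leq dP-\tfrac14P^2\leq d^2,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Each singular fibre contributes
\[
2O+\sum_iM_i\geq\tfrac12\Bigl(F-\sum_iA_i\Bigr)
\]
to $D_\pi$. By Lemma \ref{lem:volume}, every K\"ahler class $\kappa$ satisfies
\[
D_\pi\cdot\kappa^2\geq12\cdot\tfrac16\,F\cdot\kappa^2=2F\cdot\kappa^2.
\]
This violates \eqref{eq:pencil}, and proves the case $n=3$.

For $n>3$, take $X\times\CP^{n-3}$ with the product torus action and the induced map to $\CP^1$. Its K\"ahler classes are $\kappa+bH$, where $\kappa$ is K\"ahler on $X$, $H$ is the hyperplane class and $b>0$. We have
\[
(2F-D_\pi)\cdot(\kappa+bH)^{n-1}=\binom{n-1}{2}b^{n-3}\,(2F-D_\pi)\cdot\kappa^2\leq0,
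\]
so \eqref{eq:pencil} fails again.
\end{proof}

\begin{remark}\label{rem:scalar}
The class $F+\e\kappa$ is K\"ahler for $\e>0$, and $c_1(X)\cdot(F+\e\kappa)^2=6d\e+O(\e^2)$. So $X$ has K\"ahler classes of positive total scalar curvature, and so does $X\times\CP^{n-3}$.
\end{remark}

\end{document}
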